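\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\II}{\mathrm{II}_{1}}
\newcommand{\eps}{\varepsilon}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Maximal amenable mixing masas]{Maximal amenable mixing masas in nonamenable $\II$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nonamenable $\II$ factor with separable predual contains a masa that is maximal amenable. The masa can be chosen mixing and of product class, with Puk\'anszky invariant $\{\infty\}$. More generally, every diffuse amenable tracial von Neumann algebra with separable predual embeds in such a factor as a maximal amenable subalgebra with coarse orthocomplement, and a generic embedding is maximal amenable. It follows that the hyperfinite factor is the only separable $\II$ factor in which each self-adjoint element lies in a hyperfinite subfactor. We also show that every other separable $\II$ factor contains a continuum of pairwise non-conjugate mixing masas with one and the same measure--multiplicity invariant.
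\end{abstract}

\maketitle

\section{Introduction}

This paper concerns two senses in which a maximal abelian $*$-subalgebra (masa) $A$ of a $\II$ factor $M$ can be isolated from the rest of $M$. One is read from the bimodule $L^{2}(M)\ominus L^{2}(A)$, and leads to singular masas, mixing masas and masas of product class. The other is \emph{maximal amenability}, which asks that no amenable von Neumann subalgebra of $M$ properly contain $A$. We show that every separable nonamenable factor has masas that are isolated in both senses.

The study of maximal amenability began with a problem posed by Kadison in 1967: does each self-adjoint element of a $\II$ factor lie in a hyperfinite subfactor? (See \cite{Ge03}.) Popa \cite{Po83a} gave a negative answer by proving that the generator masa of a free group factor is maximal amenable. This raised the question of which amenable algebras occur as maximal amenable subalgebras of a prescribed nonamenable factor, and in particular whether an abelian one always does; see \cite{Po83a,Ge96,Sh}. The hyperfinite $\II$ factor $R$ always occurs, because $M$ has an irreducible hyperfinite subfactor \cite{Po81} and every algebra containing it is a factor. Abelian examples have been found one family at a time. They include tensor products of generator masas \cite{Sh}, the radial masa \cite{CFRW}, masas in free Bogoljubov crossed products \cite{Ho} and in operator-valued semicircular systems \cite{KV}, and masas arising from suitable subgroups \cite{BC}. These proofs use freeness or a boundary action of a group. We know of no earlier result that produces a maximal amenable masa in an arbitrary nonamenable factor.

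On the bimodule side, general existence theorems are available. A masa $A\subset M$ is \emph{mixing} if $\norm{\E_{A}(xa_{n}y)}_{2}\to0$ for all $x,y\in M\ominus A$ and all bounded weakly null sequences $(a_{n})$ in $A$ \cite{JS,CFM}. Cameron, Fang and Mukherjee showed that masas of product class are mixing \cite[Theorem 4.2]{CFM}, and asked whether every $\II$ factor has a singular masa of product class and infinite multiplicity \cite[Remark 4.8]{CFM}. Popa's coarse decomposition answered this question.

\begin{Theorem}[\cite{Po21}]\label{thm:popa}
Every $\II$ factor $M$ with separable predual has a hyperfinite subfactor $R$ such that $L^{2}(M)\ominus L^{2}(R)$ is a multiple of the coarse bimodule $L^{2}(R)\otimes L^{2}(R)$. It also has a mixing masa of infinite multiplicity.
\end{Theorem}

The masas obtained in this way lie in a hyperfinite subfactor, so they are not maximal amenable. Our main result is the following.

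\begin{Theorem}\label{thm:main}
Let $M$ be a nonamenable $\II$ factor and let $(B,\tau)$ be a diffuse amenable tracial von Neumann algebra, both with separable predual. There is a unital trace preserving embedding $B\subset M$ such that
\begin{itemize}
\item[$(i)$] $B$ is maximal amenable in $M$;
\item[$(ii)$] the $B$--$B$ bimodule $L^{2}(M)\ominus L^{2}(B)$ is isomorphic to a direct sum of infinitely many copies of $L^{2}(B)\otimes L^{2}(B)$.
\end{itemize}
\end{Theorem}

Maximal amenable subalgebras of a $\II$ factor are always diffuse, so this determines which algebras occur, and the answer does not depend on $M$. For abelian $B$, condition $(ii)$ says that $B$ is a masa of product class with Puk\'anszky invariant $\{\infty\}$. In free group factors, maximal amenability forces the orthocomplement to embed in a multiple of the coarse bimodule \cite{HJK}; here we arrange $(ii)$ as part of the construction.

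The paper is arranged as follows. Section 2 fixes notation and collects tools. Nonamenability of a factor is detected by unitaries $u_{1},\dots,u_{m}$ with $\norm{\sum u_{t}\otimes\bar u_{t}}<m$, but this criterion gives no control on $m$. An inductive construction of a masa passes to smaller and smaller corners, and needs such control. In Section 3 we find a witness of nonamenability that consists of abelian algebras, whose number is the same in all nonamenable factors (Proposition \ref{prop:witness}). In Section 4 we use it to show that any finite dimensional subalgebra has an abelian refinement $C$ such that no diffuse amenable algebra containing $C$ approximates a given element much better than $C$ does (Proposition \ref{prop:split}). Section 5 contains the proof of Theorem \ref{thm:main}, and shows that a generic embedding of $B$ in $M$ is maximal amenable (Theorem \ref{thm:generic}). In particular, a generic Haar unitary generates a maximal amenable masa.

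Section 6 has two applications. Kadison's problem has a negative answer in every separable $\II$ factor other than $R$ (Corollary \ref{cor:kadison}). Each such factor also contains a continuum of pairwise non-conjugate mixing masas of product class and infinite multiplicity (Theorem \ref{thm:continuum}). This may be compared with \cite[Theorem 6.2]{CFM}, where uncountably many mixing masas in free group factors are told apart by their left--right measures, and with \cite[Remark 6.3]{CFM} on the difficulty of distinguishing masas of product class. An approximation lemma is proved in the appendix.

Several ideas come from earlier work. Lemma \ref{lem:round} is a quantitative form of the passage from almost central vectors to matrix algebras in the proofs by Connes \cite{Co} and Popa \cite{Po86} that injectivity implies hyperfiniteness. Excluding amenable extensions by an estimate in the coarse bimodule is in the spirit of \cite{BC,Oz}. The control of the bimodule by approximate independence follows \cite{Po21}. The use of a small auxiliary matrix algebra to perform an average resembles the zig-zag product of graphs \cite{RVW}.

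\section{Preliminaries and Setup}

Apart from ultrapowers, all von Neumann algebras have separable predual and carry a faithful normal tracial state $\tau$. Subalgebras are unital unless we say otherwise, embeddings are unital and preserve the trace, and $\E_{Q}$ is the trace preserving conditional expectation onto $Q$. By Connes' theorem \cite{Co}, $Q$ is amenable if and only if it is generated by an increasing sequence of finite dimensional subalgebras. We use the following standard facts without comment. A finite dimensional tracial algebra embeds in every $\II$ factor. Two such embeddings are conjugate by a unitary, which can be taken close to $1$ in $\norm{\cdot}_{2}$ when the embeddings are close.

A \emph{partition} is a finite family of nonzero projections with sum $1$, and we identify it with the abelian algebra it spans. A finite dimensional subalgebra is \emph{rational} if its minimal projections have rational trace. In a $\II$ factor, the rational subalgebras are those contained in a matrix subfactor.

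\begin{Lemma}\label{lem:approx}
Let $Q$ be diffuse and amenable, and let $C\subset Q$ be rational. For every finite set $Y\subset Q$ and $\eps>0$ there is a rational $F$ with $C\subset F\subset Q$ and $\norm{y-\E_{F}(y)}_{2}<\eps$ for $y\in Y$.
\end{Lemma}

The proof is in the appendix. Let now $M$ be a $\II$ factor and let $C\subset M$ be finite dimensional, with minimal central projections $z_{1},\dots,z_{r}$. Write
\[
x_{C}=x-\E_{C}(x),\qquad \Delta_{C}(x)=\sum_{\alpha}z_{\alpha}xz_{\alpha}.
\]
A \emph{splitting} of $C$ is an algebra generated by $C$ and a partition in $C'\cap M$. A splitting of a splitting is again a splitting, and splittings of abelian algebras are abelian.

\subsection*{Tensor norms}
Let $\bar M$ be the conjugate algebra of $M$. For $x\in M$ and a partition $D\subset M$, put
\[
\pi(x)=x\otimes\bar x,\qquad \PP(D)=\sum_{e\in D}\pi(e),
\]
regarded as elements of $M\otimes_{\min}\bar M$. The map $\pi$ is multiplicative and preserves adjoints, and $\PP(D)$ is a projection. The norm of $\sum\pi(x_{s})$ is that of the map $\xi\mapsto\sum x_{s}\xi x_{s}^{*}$ on the Hilbert--Schmidt operators on $L^{2}(M)$.

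If $Q\subset M$ is amenable, then
\begin{equation}\label{eq:amen}
\sum_{s}\norm{\E_{Q}(x_{s})}_{2}^{2}\leq\Big\|\sum_{s}\pi(x_{s})\Big\|\qquad(x_{s}\in M).
\end{equation}
For finite dimensional $Q$, apply the contraction $\E_{Q}\otimes\bar\E_{Q}$, let $Q\otimes\bar Q$ act on $L^{2}(Q)$ by $(a\otimes\bar b)\xi=a\xi b^{*}$, and evaluate at the vector $1$. The general case follows by taking limits. If $Q$ contains the partition $D$, then \eqref{eq:amen} applied to the elements $exe'$, $e,e'\in D$, gives
\begin{equation}\label{eq:pave}
\norm{\E_{Q}(x)}_{2}^{2}\leq\norm{\PP(D)\pi(x)\PP(D)}.
\end{equation}
In the other direction, a nonamenable $\II$ factor contains unitaries $u_{1},\dots,u_{m}$ with $\norm{\frac1m\sum\pi(u_{t})}<1$ \cite{Co,Ha}. By taking powers of this average, we can make its norm as small as we like.

Let $S$ be a full matrix algebra, and identify $S\otimes\bar S$ with $\mathbf{B}(L^{2}(S))$ as above. Let $\Pi_{S}$ be the projection onto $\mathbb{C}1$. Then
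\begin{equation}\label{eq:Pi}
\Pi_{S}(a\otimes\bar b)\Pi_{S}=\tau(ab^{*})\Pi_{S}\qquad(a,b\in S).
\end{equation}
For a masa $G\subset S$, the operator $\PP(G)$ is the projection onto $G$. Two masas $G,G'$ are \emph{orthogonal} if $\tau(gg')=\tau(g)\tau(g')$ for $g\in G$ and $g'\in G'$; equivalently, $\PP(G)\PP(G')=\Pi_{S}$. If $\ell$ is prime and $n\geq1$, then $\mathbb{M}_{\ell^{n}}$ has $\ell$ pairwise orthogonal masas \cite{Po83b}. For $n=1$, take those generated by $UV^{j}$, $1\leq j\leq\ell$, where $U$ and $V$ are the clock and shift matrices. For larger $n$, take their tensor powers.

\subsection*{Independence and densities}
Fix a free ultrafilter $\omega$. We use the following case of Popa's independence theorem \cite[Theorem 0.1]{Po14}: if $C\subset M$ is finite dimensional, then there is a unitary $u\in C'\cap M^{\omega}$ such that $M$ and $uMu^{*}$ are free with amalgamation over $C$. Represent $u$ by unitaries $u_{n}\in C'\cap M$, and write $a^{(n)}=u_{n}au_{n}^{*}$. For $a,b\in M$ and $x,y\in M\ominus C$, freeness gives
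\begin{equation}\label{eq:free}
\lim_{\omega}\tau(a^{(n)}x)=0,\qquad
\lim_{\omega}\tau(y^{*}a^{(n)}xb^{(n)})=\tau(y^{*}\E_{C}(a)x\E_{C}(b)).
\end{equation}
When $C=\mathbb{C}1$, it follows that for all $a,b,x,y\in M$,
\begin{equation}\label{eq:free2}
\lim_{\omega}\tau(y^{*}a^{(n)}xb^{(n)})=\tau(a)\tau(b)\tau(y^{*}x)+\big(\tau(ab)-\tau(a)\tau(b)\big)\overline{\tau(y)}\tau(x).
\end{equation}
In particular, if $p$ is a projection and $\tau(x)=0$, then $\norm{p^{(n)}xp^{(n)}}_{2}\to\tau(p)\norm{x}_{2}$. We thus recover Popa's \emph{local quantization}: given a finite set $Y\subset M$ and $\eps>0$, there are nonzero projections $p$ of arbitrarily small trace with
\begin{equation}\label{eq:quant}
\norm{pyp-\tau(y)p}_{2}\leq\eps\norm{p}_{2}\qquad(y\in Y).
\end{equation}

\begin{Definition}
For finite dimensional $C\subset M$ and $x\in M$, let $g_{x,C}$ be the positive element of $C\otimes C^{\op}$ determined by
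\[
\langle ax_{C}b,x_{C}\rangle=(\tau\otimes\tau)\big((a\otimes b^{\op})g_{x,C}\big)\qquad(a,b\in C).
\]
For finite dimensional $C\subset C_{1}\subset M$ and a finite set $Y\subset M$, put
\[
d_{Y}(C,C_{1})=\max_{x\in Y}\norm{g_{x,C_{1}}-g_{x,C}}_{1}.
\]
\end{Definition}

For abelian $C$, the element $g_{x,C}$ is the density of the left--right measure of $x_{C}$ with respect to the product measure. In general, when $g_{x,C}$ is viewed in $C_{1}\otimes C_{1}^{\op}$, it is the density of the functional $a\otimes b^{\op}\mapsto\langle\E_{C}(a)x_{C}\E_{C}(b),x_{C}\rangle$.

\begin{Lemma}\label{lem:flat}
Let $C\subset M$ be finite dimensional, $Y\subset M$ finite and $\eps>0$.
\begin{itemize}
\item[$(i)$] If $C_{1}\supset C$ is finite dimensional, then $d_{Y}(C,uC_{1}u^{*})<\eps$ for some unitary $u\in C'\cap M$.
\item[$(ii)$] If $C$ is rational, then it has a rational splitting $C_{1}$ with $d_{Y}(C,C_{1})<\eps$ and $\norm{\Delta_{C_{1}}(x_{C_{1}})}_{2}^{2}<\eps$ for $x\in Y$.
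\end{itemize}
\end{Lemma}

\begin{proof}
$(i)$ By the first limit in \eqref{eq:free}, $x_{u_{n}C_{1}u_{n}^{*}}\to x_{C}$ in $\norm{\cdot}_{2}$. By the second, $g_{x,u_{n}C_{1}u_{n}^{*}}$, transported to the finite dimensional algebra $C_{1}\otimes C_{1}^{\op}$, converges to $g_{x,C}$. The transport fixes $g_{x,C}$, since $u_{n}$ commutes with $C$.

$(ii)$ Take a rational splitting whose minimal central projections $z$ have trace at most $t$. By $(i)$, it has a conjugate $C_{1}$, again a splitting of $C$, with $d_{Y}(C,C_{1})<\eps/2$. Then
\[
\norm{\Delta_{C_{1}}(x_{C_{1}})}_{2}^{2}=\sum_{z}(\tau\otimes\tau)\big((z\otimes z^{\op})g_{x,C_{1}}\big)\leq\frac{\eps}{2}+t\norm{g_{x,C}},
\]
which is less than $\eps$ if $t$ was chosen small enough.
\end{proof}

\section{A Uniform Witness of Nonamenability}

The first lemma is a converse to \eqref{eq:amen}. It is essential that its constants do not depend on the number of elements involved.

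\begin{Lemma}\label{lem:round}
Let $N$ be a $\II$ factor and $0<\delta<1$. Let $x_{1},\dots,x_{n}\in N$ satisfy $\sum x_{s}^{*}x_{s}\leq1$ and $\sum x_{s}x_{s}^{*}\leq1$. Suppose that $\sum_{s}\norm{\E_{F}(x_{s})}_{2}^{2}\leq\delta^{2}$ for every finite dimensional $F\subset N$. Then there is a projection $q\in N$ with
\[
\tau(1-q)\leq\delta,\qquad\Big\|\sum_{s}\pi(qx_{s}q)\Big\|\leq23\sqrt{\delta}.
\]
\end{Lemma}

\begin{proof}
For a possibly nonunital full matrix algebra $F\subset N$ with unit $f\neq0$, let $\E_{F}$ be the orthogonal projection onto $F$. Call $F$ \emph{heavy} if $\sum_{s}\norm{\E_{F}(x_{s})}_{2}^{2}>\delta\tau(f)$. Take a maximal family of heavy algebras with mutually orthogonal units $f_{i}$. The hypothesis, applied to finite direct sums of these algebras with $1$ adjoined, gives $\sum\tau(f_{i})\leq\delta$. Put $q=1-\sum f_{i}$ and $y_{s}=qx_{s}q$. The factor $N_{0}=qNq$, with normalized trace $\tau_{0}$, contains no heavy algebra.

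We claim that for every orthonormal family $\eta_{1},\dots,\eta_{k}$ in $L^{2}(N_{0},\tau_{0})$,
\begin{equation}\label{eq:folner}
\sum_{s}\sum_{i,j=1}^{k}\abs{\langle y_{s}\eta_{j},\eta_{i}\rangle}^{2}\leq\delta k.
\end{equation}
By density we may assume that $\eta_{i}\in N_{0}$. Given $\eps>0$, choose a projection $p\in N_{0}$ with $0<\tau_{0}(p)\leq1/k$ that satisfies \eqref{eq:quant} in $N_{0}$ for all the elements $\eta_{i}^{*}\eta_{j}$ and $\eta_{i}^{*}y_{s}\eta_{j}$. Consider the row $T=(\eta_{1}p,\dots,\eta_{k}p)$. Since $k\tau_{0}(p)\leq1$, the partial isometry in its polar decomposition extends to a row $W=(w_{1},\dots,w_{k})$ over $N_{0}$ with $W^{*}W=1_{k}\otimes p$ and $T=W\abs{T}$. We have $\abs{t-1}\leq\abs{t^{2}-1}$ for $t\geq0$, so
\[
\sum_{i}\norm{\eta_{i}p-w_{i}}_{2}^{2}\leq\sum_{i,j}\norm{p\eta_{i}^{*}\eta_{j}p-\delta_{ij}p}_{2}^{2}\leq k^{2}\eps^{2}\norm{p}_{2}^{2}.
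\]
Consequently
\[
\frac{\tau(w_{i}^{*}y_{s}w_{j})}{\tau(p)}=\langle y_{s}\eta_{j},\eta_{i}\rangle+O(\eps),
\]
where the implied constant depends only on the $\eta_{i}$. The elements $w_{i}w_{j}^{*}$ are matrix units of an algebra $F\subset N_{0}$ whose unit has trace $k\tau(p)$, and
\[
\norm{\E_{F}(x_{s})}_{2}^{2}=\frac{1}{\tau(p)}\sum_{i,j}\abs{\tau(w_{i}^{*}y_{s}w_{j})}^{2}.
\]
As $F$ is not heavy, we obtain \eqref{eq:folner} by letting $\eps\to0$.

Let $\Phi(\xi)=\sum y_{s}\xi y_{s}^{*}$, acting on the Hilbert--Schmidt operators on $L^{2}(N_{0})$. Let $\xi$ be a positive finite rank operator of Hilbert--Schmidt norm $1$, with nonzero eigenvalues $\lambda_{i}$ and orthonormal eigenvectors $\eta_{i}$. The matrix $m_{ij}=\sum_{s}\abs{\langle y_{s}\eta_{j},\eta_{i}\rangle}^{2}$ has row and column sums at most $1$. Hence $\sum m_{ij}\max(\lambda_{i},\lambda_{j})^{2}\leq2$. With $I_{t}=\{i:\lambda_{i}^{2}>t\}$, inequality \eqref{eq:folner} gives
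\[
\sum_{i,j}m_{ij}\min(\lambda_{i},\lambda_{j})^{2}=\int_{0}^{\infty}\sum_{i,j\in I_{t}}m_{ij}\,dt\leq\delta\int_{0}^{\infty}\abs{I_{t}}\,dt=\delta.
\]
By the Cauchy--Schwarz inequality, $\langle\Phi(\xi),\xi\rangle=\sum m_{ij}\lambda_{i}\lambda_{j}\leq\sqrt{2\delta}$. Since $\Phi$ preserves positivity, for positive unit vectors $\xi,\zeta$ we get
\[
0\leq\langle\Phi(\xi),\zeta\rangle\leq\langle\Phi(\xi+\zeta),\xi+\zeta\rangle\leq4\sqrt{2\delta}.
\]
Every unit vector is a combination, with unimodular coefficients, of four positive vectors whose norms add up to at most $2$. Therefore $\norm{\Phi}\leq16\sqrt{2\delta}\leq23\sqrt{\delta}$.
\end{proof}

In the next result, the number $d$ of partitions depends only on the accuracy required. Their size $K$ is allowed to depend on the factor.

\begin{Proposition}\label{prop:witness}
Let $\ell$ be a prime and $d=\ell^{2}$. In every nonamenable $\II$ factor $N$ there are partitions $A_{1},\dots,A_{d}$, all consisting of $K$ projections of trace $1/K$ for some $K$, and projections $q_{i}\in A_{i}'\cap N$ with $\tau(1-q_{i})\leq1/\ell$, such that
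\[
\Big\|\frac1d\sum_{i=1}^{d}\PP(A_{i})\pi(q_{i})\Big\|\leq\frac{3}{\ell}.
\]
\end{Proposition}

\begin{proof}
Choose $\delta>0$ with $\ell^{3}\delta\leq1$ and $23\ell\sqrt{\delta}\leq1$, and $\rho>0$ with $(\ell^{2}+1)\rho^{2}\leq\delta^{2}$. Take unitaries $u_{1},\dots,u_{m}\in N$ with $\norm{\frac1m\sum\pi(u_{t})}\leq\rho$. For amenable $Q\subset N$, put
\[
\Psi(Q)=\sum_{t,t'=1}^{m}\norm{\E_{Q}(u_{t}^{*}u_{t'})}_{2}^{2}.
\]
By \eqref{eq:amen}, $\Psi(Q)\leq m^{2}\rho^{2}$. Let $\sigma$ be the supremum of $\Psi$ over the matrix subfactors of size $\ell^{n}$, $n\geq1$. Choose one of them, $S\cong\mathbb{M}_{K}$, with $\Psi(S)>\sigma-\rho^{2}$, and write $N=S\otimes N_{1}$.

A finite dimensional $F\subset N_{1}$ lies in a hyperfinite subfactor of $N_{1}$, and the latter is generated by increasing matrix subfactors whose sizes are powers of $\ell$. Hence $\Psi(S\otimes F)\leq\sigma$. Each term of $\Psi$ increases with the algebra, so
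\[
\norm{\E_{S\otimes F}(u_{t}^{*}u_{t'})}_{2}^{2}\leq\norm{\E_{S}(u_{t}^{*}u_{t'})}_{2}^{2}+\rho^{2}\qquad\text{for all }t,t'\text{ and }F.
\]
Pick $v_{1},\dots,v_{\ell}$ independently and uniformly from the list $u_{1},\dots,u_{m}$. The expectation of $\sum_{k\neq l}\norm{\E_{S}(v_{k}^{*}v_{l})}_{2}^{2}$ is at most $\ell^{2}\rho^{2}$. So for some choice,
\begin{equation}\label{eq:small}
\norm{\E_{S\otimes F}(v_{k}^{*}v_{l})}_{2}\leq\delta\qquad\text{for all }k\neq l\text{ and all finite dimensional }F\subset N_{1}.
\end{equation}

Fix $k\neq l$, and expand $v_{k}^{*}v_{l}=\sum_{s}b_{s}\otimes x_{s}$ in an orthonormal basis $(b_{s})$ of $L^{2}(S)$. Applying $\E_{N_{1}}$ to the unitarity relations gives $\sum x_{s}^{*}x_{s}=\sum x_{s}x_{s}^{*}=1$. By \eqref{eq:small}, Lemma \ref{lem:round} applies to the $x_{s}$ in $N_{1}$. Let $q\in N_{1}$ be the infimum of the resulting projections over all pairs $k\neq l$. Then $\tau(1-q)\leq\ell^{2}\delta\leq1/\ell$, and by \eqref{eq:Pi},
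\[
\norm{\Pi_{S}\,\pi(qv_{k}^{*}v_{l}q)\,\Pi_{S}}=\Big\|\sum_{s}\pi(qx_{s}q)\Big\|\leq23\sqrt{\delta}\leq\frac1\ell.
\]
Thus the projections $\Pi_{k}=\pi(v_{k})\Pi_{S}\pi(q)\pi(v_{k})^{*}$ satisfy $\norm{\Pi_{k}\Pi_{l}}\leq1/\ell$ for $k\neq l$. The norm of $\sum_{k}\Pi_{k}$ equals that of the matrix $(\Pi_{k}\Pi_{l})_{k,l}$, so it is at most $2$.

It remains to replace $S$ by abelian algebras. Let $G_{1},\dots,G_{\ell}$ be pairwise orthogonal masas of $S$. The projections $\PP(G_{j})-\Pi_{S}$ are mutually orthogonal, so $\sum_{j}\PP(G_{j})\leq\ell\,\Pi_{S}+1$. For $i=(k,j)$, put $A_{i}=v_{k}G_{j}v_{k}^{*}$ and $q_{i}=v_{k}qv_{k}^{*}$. Since $q$ commutes with $S$,
\[
0\leq\sum_{i}\PP(A_{i})\pi(q_{i})\leq\sum_{k}(\ell\,\Pi_{k}+1)\leq3\ell.
\]
Divide by $d=\ell^{2}$.
\end{proof}

\section{Splittings of Finite Dimensional Subalgebras}

From now on $M$ is a nonamenable $\II$ factor. We first treat an element that lies in a matrix subfactor together with the algebra to be split.

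\begin{Lemma}\label{lem:key}
Let $C\subset F\subset M$, where $F$ is a matrix subfactor, and let $y\in F$ satisfy $\Delta_{C}(y)=0$. Let $Y\subset M$ be finite and $\eps>0$. Then $C$ has a rational splitting $C_{1}$ such that
\begin{itemize}
\item[$(i)$] $\norm{\E_{Q}(y)}_{2}\leq\eps$ for every amenable $Q$ with $C_{1}\subset Q\subset M$;
\item[$(ii)$] $d_{Y}(C,C_{1})\leq\eps+2\max_{x\in Y}\norm{\Delta_{C}(x_{C})}_{2}^{2}$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $z_{1},\dots,z_{r}$ be the minimal central projections of $C$. Choose a prime $\ell\geq r$ with $4r^{2}\norm{y}\ell^{-1/2}\leq\eps$, and put $d=\ell^{2}$. Write
\[
M=F\otimes N,\qquad N=\mathbb{M}_{d}\otimes N_{0},
\]
and apply Proposition \ref{prop:witness} to the nonamenable factor $N_{0}$. Note that $N_{0}$ depends on $d$; this is why $d$ must not depend on the factor in that proposition.

Let $G_{1},\dots,G_{r}$ be pairwise orthogonal masas of $\mathbb{M}_{d}$, and let $f^{\alpha}_{1},\dots,f^{\alpha}_{d}$ be the minimal projections of $G_{\alpha}$. Given unitaries $w_{1},\dots,w_{r}\in N_{0}$, define partitions $D_{\alpha}$ and projections $c_{\alpha}$ in $N$ by
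\[
D_{\alpha}=\{f_{i}^{\alpha}\otimes w_{\alpha}hw_{\alpha}^{*}:1\leq i\leq d,\ h\in A_{i}\},\qquad c_{\alpha}=\sum_{i}f_{i}^{\alpha}\otimes w_{\alpha}q_{i}w_{\alpha}^{*}.
\]
Then $c_{\alpha}$ commutes with $D_{\alpha}$, and $\tau(1-c_{\alpha})\leq1/\ell$. Given also a unitary $u\in N$, put
\[
C_{1}=\bigoplus_{\alpha}Cz_{\alpha}\otimes uD_{\alpha}u^{*}.
\]
This is a rational splitting of $C$. We show that $(i)$ holds for all choices of the $w_{\alpha}$ and $u$, and that $(ii)$ holds for some choice.

$(i)$ Since $u$ commutes with $F$, we may assume that $u=1$. The operator
\[
R_{\alpha}=\PP(D_{\alpha})\pi(c_{\alpha})=\sum_{i}\pi(f_{i}^{\alpha})\otimes\pi(w_{\alpha})\PP(A_{i})\pi(q_{i})\pi(w_{\alpha})^{*}
\]
is a projection dominated by $\PP(G_{\alpha})\otimes1$. Put $\Pi=\Pi_{\mathbb{M}_{d}}\otimes1$. For $\alpha\neq\beta$, the orthogonality of $G_{\alpha}$ and $G_{\beta}$ gives $R_{\alpha}R_{\beta}=R_{\alpha}\Pi R_{\beta}$. By \eqref{eq:Pi},
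\[
\norm{R_{\alpha}\Pi}^{2}=\norm{\Pi R_{\alpha}\Pi}=\Big\|\frac1d\sum_{i}\PP(A_{i})\pi(q_{i})\Big\|\leq\frac3\ell.
\]
Hence $\norm{R_{\alpha}R_{\beta}}\leq3/\ell$.

Let $Q\supset C_{1}$ be amenable. It contains the partition $D=\{z_{\alpha}\otimes e:1\leq\alpha\leq r,\ e\in D_{\alpha}\}$. For $\alpha\neq\beta$ and $y_{\alpha\beta}=z_{\alpha}yz_{\beta}$, we have
\[
\PP(D)\,\pi(y_{\alpha\beta}\otimes c_{\alpha}c_{\beta})\,\PP(D)=\pi(y_{\alpha\beta})\otimes R_{\alpha}R_{\beta}.
\]
By \eqref{eq:pave} and the estimate $\norm{1-c_{\alpha}c_{\beta}}_{2}\leq2\ell^{-1/2}$,
\[
\norm{\E_{Q}(y_{\alpha\beta}\otimes1)}_{2}\leq(\sqrt3+2)\norm{y}\ell^{-1/2}.
\]
Since $y=\sum_{\alpha\neq\beta}y_{\alpha\beta}$, this proves $(i)$.

$(ii)$ For $x\in Y$, put $x^{\circ}=x-\Delta_{C}(x)$. The algebra $C_{1}$ commutes with the $z_{\alpha}$, so the range and the kernel of $\Delta_{C}$ are orthogonal $C_{1}$--bimodules, and the range contains $C_{1}$. Therefore $g_{x,C_{1}}-g_{x^{\circ},C_{1}}$ is positive, with $1$--norm
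\[
\norm{\Delta_{C}(x)-\E_{C_{1}}(x)}_{2}^{2}\leq\norm{\Delta_{C}(x_{C})}_{2}^{2}.
\]
The same bound holds for $g_{x,C}-g_{x^{\circ},C}$. It suffices to make $\norm{g_{x^{\circ},C_{1}}-g_{x^{\circ},C}}_{1}\leq\eps$.

For all choices of the $w_{\alpha}$ and $u$, the algebra $C_{1}$ is identified with the same finite dimensional tracial algebra $C\otimes\mathbb{C}^{dK}$. So it suffices to make the differences
\begin{equation}\label{eq:diff}
\langle(c\otimes ueu^{*})\,x^{\circ}\,(c'\otimes ue'u^{*}),x^{\circ}\rangle-\tau(e)\tau(e')\langle cx^{\circ}c',x^{\circ}\rangle
\end{equation}
arbitrarily small, for $e\in D_{\alpha}$, $e'\in D_{\beta}$ and matrix units $c\in Cz_{\alpha}$, $c'\in Cz_{\beta}$. They vanish when $\alpha=\beta$. Let $\alpha\neq\beta$, and write $x^{\circ}=\sum b_{s}\otimes x_{s}$ with $b_{s}\in F$ and $x_{s}\in N$. Then \eqref{eq:diff} equals
\[
\sum_{s,t}\tau(b_{t}^{*}cb_{s}c')\Big(\tau(x_{t}^{*}\,ueu^{*}\,x_{s}\,ue'u^{*})-\tau(e)\tau(e')\tau(x_{t}^{*}x_{s})\Big).
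\]
If $e=f_{i}^{\alpha}\otimes w_{\alpha}hw_{\alpha}^{*}$ and $e'=f_{j}^{\beta}\otimes w_{\beta}h'w_{\beta}^{*}$, then
\[
\tau(ee')=d^{-2}\,\tau(w_{\alpha}hw_{\alpha}^{*}\,w_{\beta}h'w_{\beta}^{*}).
\]
Using the first limit in \eqref{eq:free} in $N_{0}$, choose $w_{1},\dots,w_{r}$ one after another so that all these numbers are as close as we wish to $(dK)^{-2}=\tau(e)\tau(e')$. Then choose $u$ by \eqref{eq:free2}, applied in $N$. This makes the differences \eqref{eq:diff} as small as we wish.
\end{proof}

A general element of $M$ need not generate an amenable algebra together with $C$. The next result deals with it by applying Lemma \ref{lem:key} to its best amenable approximation.

\begin{Proposition}\label{prop:split}
Let $C\subset M$ be rational, $Y\subset M$ finite, $x\in Y$ and $\eps>0$. Then $C$ has a rational splitting $C_{2}$ with $d_{Y}(C,C_{2})\leq\eps$, such that
\begin{equation}\label{eq:four}
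\norm{x-\E_{C_{2}}(x)}_{2}\leq4\norm{x-\E_{Q}(x)}_{2}+\eps
\end{equation}
for every diffuse amenable $Q$ with $C_{2}\subset Q\subset M$.
\end{Proposition}

\begin{proof}
Let $\delta=\min(1,\eps/13)$. By Lemma \ref{lem:flat}, $C$ has a rational splitting $C_{1}$ with $d_{Y}(C,C_{1})\leq\delta$ and $\norm{\Delta_{C_{1}}(x'_{C_{1}})}_{2}\leq\delta$ for all $x'\in Y$. Put $x^{\circ}=x-\Delta_{C_{1}}(x)$, so that $x-x^{\circ}$ is within $\delta$ of $C_{1}$.

Among the diffuse amenable subalgebras containing $C_{1}$, choose $Q_{0}$ for which $\norm{\E_{Q_{0}}(x^{\circ})}_{2}$ is within $\delta$ of its supremum. Put $y=\E_{Q_{0}}(x^{\circ})$. By Lemma \ref{lem:approx} there is a rational $F_{0}$ with $C_{1}\subset F_{0}\subset Q_{0}$ such that $y_{0}=\E_{F_{0}}(y)$ is within $\delta$ of $y$. Both expectations are $C_{1}$--bimodular, so $\Delta_{C_{1}}(y_{0})=0$. Enlarge $F_{0}$ to a matrix subfactor of $M$, and apply Lemma \ref{lem:key} to $C_{1}$ and $y_{0}$ with tolerance $\delta$. We get a rational splitting $C_{2}$ of $C_{1}$, and hence of $C$, with $d_{Y}(C,C_{2})\leq4\delta$.

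Let $Q\supset C_{2}$ be diffuse and amenable. The choice of $Q_{0}$ gives
\[
\norm{\E_{Q}(x^{\circ})}_{2}\leq\norm{y}_{2}+\delta.
\]
The choice of $C_{2}$ gives $\norm{\E_{Q}(y)}_{2}\leq2\delta$, and so
\[
\norm{\E_{Q}(x^{\circ})}_{2}\leq\norm{x^{\circ}-y}_{2}+2\delta.
\]
Since $\norm{y}_{2}^{2}+\norm{x^{\circ}-y}_{2}^{2}=\norm{x^{\circ}}_{2}^{2}$, we conclude that $\norm{\E_{Q}(x^{\circ})}_{2}\leq2^{-1/2}\norm{x^{\circ}}_{2}+2\delta$. As $1-2^{-1/2}>1/4$,
\[
\norm{x-\E_{Q}(x)}_{2}\geq\norm{x^{\circ}-\E_{Q}(x^{\circ})}_{2}-\delta\geq\tfrac14\norm{x^{\circ}}_{2}-3\delta.
\]
Finally $\norm{x-\E_{C_{2}}(x)}_{2}\leq\norm{x^{\circ}}_{2}+\delta$, and \eqref{eq:four} follows.
\end{proof}

\section{Maximal Amenable Embeddings}

We begin with an observation about splittings. Let $B$ be diffuse, let $B_{0}\subset B$ be finite dimensional, and let $\theta:B_{0}\to M$ be an embedding. For every splitting $C$ of $\theta(B_{0})$ in $M$, the map $\theta$ extends to a trace preserving isomorphism from a subalgebra of $B$ onto $C$. Indeed, for each minimal central projection $z$ of $B_{0}$, the algebra $(B_{0}'\cap B)z$ is diffuse, so it contains a partition of $z$ with any prescribed traces.

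\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\norm{\cdot}_{2}$--dense sequences $(b_{n})$ in $B$ and $(x_{n})$ in $M$, such that every term of $(x_{n})$ is repeated infinitely often. We construct rational subalgebras
\[
\mathbb{C}1=B_{1}\subset C_{1}\subset B_{2}\subset C_{2}\subset\cdots\subset B,
\]
compatible embeddings of them in $M$, which we treat as inclusions, and increasing finite sets $Y_{n}\subset M$.

Suppose that $B_{n}\subset M$ is given. Each irreducible $B_{n}$--bimodule occurs infinitely often in $M\ominus B_{n}$. Hence there are $y_{n,1},\dots,y_{n,n}\in M\ominus B_{n}$ with
\begin{equation}\label{eq:test}
\langle ay_{n,s}b,y_{n,t}\rangle=\delta_{st}\,\tau(a)\tau(b)\qquad(a,b\in B_{n}).
\end{equation}
Let $Y_{n}$ consist of $Y_{n-1}$ (with $Y_{0}=\emptyset$), the element $x_{n}$, and all the elements $y_{n,s}+i^{k}y_{n,t}$, $0\leq k\leq3$. By Proposition \ref{prop:split}, $B_{n}$ has a rational splitting $C_{n}\subset M$ with $d_{Y_{n}}(B_{n},C_{n})\leq2^{-n}$ and
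\begin{equation}\label{eq:stage}
\norm{x_{n}-\E_{C_{n}}(x_{n})}_{2}\leq4\norm{x_{n}-\E_{Q}(x_{n})}_{2}+2^{-n}
\end{equation}
for all diffuse amenable $Q\supset C_{n}$. By the observation above, we may regard $C_{n}$ as a subalgebra of $B$. By Lemma \ref{lem:approx}, choose a rational $B_{n+1}\subset B$ that contains $C_{n}$ and is within $2^{-n}$ of each of $b_{1},\dots,b_{n}$. Extend the embedding of $C_{n}$ to $B_{n+1}$. By Lemma \ref{lem:flat}$(i)$, the extension can be chosen so that $d_{Y_{n}}(C_{n},B_{n+1})\leq2^{-n}$. This completes the induction step. The union of the $B_{n}$ is dense in $B$, so we obtain an embedding $B\subset M$.

$(i)$ Let $Q$ be amenable with $B\subset Q\subset M$. Then $Q$ is diffuse, and \eqref{eq:stage} applies to it for every $n$. It follows that
\[
\norm{x-\E_{B}(x)}_{2}\leq4\norm{x-\E_{Q}(x)}_{2}
\]
for every term $x$ of the sequence $(x_{n})$, and by density for every $x\in M$. Taking $x\in Q$ gives $Q=B$.

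$(ii)$ Put $\mathcal{B}=B\bar\otimes B^{\op}$ and $\mathcal{H}=L^{2}(M)\ominus L^{2}(B)$, and write $x_{B}=x-\E_{B}(x)$. For $x\in Y_{n}$, the sequence $(g_{x,B_{m}})_{m}$ converges in $L^{1}(\mathcal{B})$ to an element $g_{x}\geq0$ with
\begin{equation}\label{eq:tail}
\norm{g_{x}-g_{x,B_{n}}}_{1}\leq2^{2-n}.
\end{equation}
Since $x_{B_{m}}\to x_{B}$ in $\norm{\cdot}_{2}$, we have $\langle ax_{B}b,x_{B}\rangle=(\tau\otimes\tau)((a\otimes b^{\op})g_{x})$ for $a,b\in\bigcup B_{m}$, and then for $a,b\in B$. So the bimodule generated by $x_{B}$ is isomorphic to the one generated by $g_{x}^{1/2}$ in $L^{2}(\mathcal{B})$. These vectors $x_{B}$ are dense in $\mathcal{H}$. Therefore $\mathcal{H}$ is a normal $\mathcal{B}$--module.

It remains to compute its dimension. By polarization, \eqref{eq:test} and \eqref{eq:tail}, the functionals
\[
a\otimes b^{\op}\mapsto\langle a(y_{n,s})_{B}\,b,(y_{n,t})_{B}\rangle
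\]
have densities $g_{st}$ with $\norm{g_{st}-\delta_{st}}_{1}\leq2^{2-n}$. The matrix $G=(g_{st})$ is a positive element of $L^{1}(\mathbb{M}_{n}\otimes\mathcal{B})$. If $e$ is its support, then the vectors $(y_{n,s})_{B}$ generate a submodule isomorphic to the space of rows $L^{2}(\mathcal{B})^{n}e$, and
\[
(\mathrm{Tr}\otimes\tau\otimes\tau)(1-e)\leq\norm{1-G}_{1}\leq n^{2}2^{2-n}.
\]
Thus, for each nonzero central projection $z\in\mathcal{B}$,
\[
\dim_{\mathcal{B}}(z\mathcal{H})\geq n\,(\tau\otimes\tau)(z)-n^{2}2^{2-n}\qquad\text{for all }n.
\]
So the centre-valued dimension of $\mathcal{H}$ is infinite almost everywhere. As $\mathcal{H}$ is separable, $\mathcal{H}\cong L^{2}(\mathcal{B})\otimes\ell^{2}$.
\end{proof}

The embeddings of $B$ in $M$ form a Polish space under pointwise convergence in $\norm{\cdot}_{2}$. For $B=L^{\infty}(S^{1})$, this is the space of Haar unitaries of $M$.

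\begin{Theorem}\label{thm:generic}
Let $M$ and $B$ be as in Theorem \ref{thm:main}. The embeddings $\theta:B\to M$ for which $\theta(B)$ is maximal amenable form a comeager set.
\end{Theorem}

\begin{proof}
For $x\in M$ and $m\geq1$, let $\mathcal{U}(x,m)$ be the set of embeddings $\theta$ for which there are a finite dimensional $B_{0}\subset B$ and $\eps<1/m$ such that
\[
\norm{x-\E_{\theta(B_{0})}(x)}_{2}\leq4\norm{x-\E_{Q}(x)}_{2}+\eps
\]
for all diffuse amenable $Q\supset\theta(B_{0})$. This set is open. Indeed, an embedding close to $\theta$ agrees on $B_{0}$ with $u\theta(\cdot)u^{*}$ for a unitary $u$ close to $1$, and it satisfies the same inequality with $\eps$ replaced by $\eps+5\norm{u^{*}xu-x}_{2}$.

It is also dense. By Lemma \ref{lem:approx}, a neighbourhood of a given $\theta$ contains all embeddings that agree with $\theta$ on some rational $B_{1}\subset B$. Apply Proposition \ref{prop:split} to $\theta(B_{1})$, and extend $\theta|_{B_{1}}$ to an isomorphism from a subalgebra $B_{0}\subset B$ onto the resulting splitting. This isomorphism and $\theta|_{B_{0}}$ are conjugate by a unitary, which necessarily commutes with $\theta(B_{1})$. The corresponding conjugate of $\theta$ lies in the neighbourhood and in $\mathcal{U}(x,m)$.

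If $\theta\in\mathcal{U}(x,m)$ for all $m$ and all $x$ in a countable dense set, then $\theta(B)$ is maximal amenable, as in part $(i)$ of the preceding proof.
\end{proof}

\section{Mixing Masas in Nonamenable Factors}

\begin{Corollary}\label{cor:kadison}
For a $\II$ factor $M$ with separable predual, the following are equivalent.
\begin{itemize}
\item[$(i)$] $M$ is not hyperfinite.
\item[$(ii)$] $M$ has a maximal amenable masa that is mixing and of product class, with Puk\'anszky invariant $\{\infty\}$.
\item[$(iii)$] Some self-adjoint element of $M$ lies in no hyperfinite subfactor.
\end{itemize}
\end{Corollary}

\begin{proof}
$(i)\Rightarrow(ii)$. Apply Theorem \ref{thm:main} with $B=L^{\infty}[0,1]$. A maximal amenable abelian algebra is a masa, and masas of product class are mixing by \cite[Theorem 4.2]{CFM}.

$(ii)\Rightarrow(iii)$. Take a self-adjoint generator of the masa. A hyperfinite subfactor containing it would properly contain the masa.

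$(iii)\Rightarrow(i)$ is clear.
\end{proof}

\begin{Theorem}\label{thm:continuum}
Every nonamenable $\II$ factor $M$ with separable predual contains mixing masas $A_{t}$, $0<t<1$, of product class and with Puk\'anszky invariant $\{\infty\}$, no two of which are conjugate by an automorphism of $M$. In particular, they all have the same measure--multiplicity invariant.
\end{Theorem}

\begin{proof}
Let $B=L^{\infty}[0,1]\oplus R$, with the trace that gives weight $t$ to the unit $p$ of the first summand. Embed $B$ in $M$ as in Theorem \ref{thm:main}. Let $A_{0}\subset R$ be a masa of product class, for example $L(\mathbb{Z})\subset L(\mathbb{Z}\wr\mathbb{Z})$ for the acting copy of $\mathbb{Z}$, which is malnormal. Put $A_{t}=Bp\oplus A_{0}$.

As an $A_{t}$--bimodule, $L^{2}(B)\ominus L^{2}(A_{t})$ is contained in a multiple of the coarse bimodule, and $L^{2}(M)\ominus L^{2}(B)$ is an infinite multiple of it. Hence $L^{2}(M)\ominus L^{2}(A_{t})$ is an infinite multiple of the coarse bimodule. It has no nonzero central vectors, so $A_{t}$ is a masa. This masa is of product class, has Puk\'anszky invariant $\{\infty\}$, and is mixing.

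Consider the projections $q\in A_{t}$ for which $A_{t}q$ is maximal amenable in $qMq$. The projection $p$ is one of them: if $Bp\subset Q\subset pMp$ with $Q$ amenable, then $Q\oplus R$ is amenable and contains $B$, so $Q=Bp$. On the other hand, if $q_{1}=q(1-p)\neq0$, then $A_{t}q$ is properly contained in the amenable algebra $A_{t}qp\oplus q_{1}Rq_{1}$. So $p$ is the largest such projection, and $t=\tau(p)$ is a conjugacy invariant of $A_{t}$.
\end{proof}

\begin{Remark}
Separability cannot be dropped from Corollary \ref{cor:kadison}. In an ultrapower of a $\II$ factor, self-adjoint elements with the same distribution are unitarily conjugate, so each of them lies in a hyperfinite subfactor. We do not know whether the masa in Corollary \ref{cor:kadison} can always be chosen to contain every amenable subalgebra that has diffuse intersection with it.
\end{Remark}

\appendix
\section{An Approximation Lemma}

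\begin{proof}[Proof of Lemma \ref{lem:approx}]
We first find $F$ without requiring it to be rational. Let $e^{i}_{st}$ be matrix units for $C$, and put $e=\sum_{i}e^{i}_{11}$. Every $y\in Q$ is the finite sum of the elements $e^{i}_{s1}(e^{i}_{1s}ye^{j}_{t1})e^{j}_{1t}$. If a finite dimensional $F_{0}\subset eQe$ contains the projections $e^{i}_{11}$, then the span of the spaces $e^{i}_{s1}F_{0}e^{j}_{1t}$ is a finite dimensional subalgebra of $Q$ that contains $C$. Replacing $Q$ by $eQe$, we may therefore assume that $C$ is a partition.

By Connes' theorem and the type decomposition,
\[
Q\cong(Z_{0}\bar\otimes R)\oplus\bigoplus_{n\geq1}(Z_{n}\otimes\mathbb{M}_{n}),
\]
where the $Z_{n}$ are abelian and possibly zero. Write $R=\bar\otimes\,\mathbb{M}_{2}$, and let $\mathcal{D}\subset Q$ be the diagonal masa. It contains a partition with the same centre-valued traces as $C$. After a unitary conjugation, we may thus assume that $C\subset\mathcal{D}$. The algebra $Q$ is generated by an increasing sequence of subalgebras that are finite direct sums $\bigoplus_{j}(Z'_{j}\otimes\mathbb{M}_{n_{j}})$, with $Z'_{j}$ abelian and with diagonal $\mathcal{D}$. Approximate the elements of $Y$ in one of these subalgebras by matrices whose entries have finite spectrum. The diagonal entries of the projections of $C$ are themselves projections. Replacing each $Z'_{j}$ by the finite dimensional algebra generated by all these entries, we obtain $F$.

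Now we make $F$ rational. Since $Q$ is diffuse, so is $F'\cap Q$. Hence there is a projection $q\in F'\cap Q$, with trace as close to $1$ as we wish, such that the minimal projections of $qF$ have rational trace. The algebra $qF\oplus(1-q)C$ contains $C$. It is rational, because $\tau((1-q)f)=\tau(f)-\tau(qf)$ is rational for every minimal projection $f$ of $C$. When $\tau(1-q)$ is small, it still approximates $Y$ within $\eps$.
\end{proof}

\end{document}
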